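\documentclass{amsart}
\usepackage{amssymb}
\usepackage[shortlabels]{enumitem}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathcal{H}^2}
\newcommand{\pr}{\operatorname{pr}}

\begin{document}

\title[Area-minimizing surfaces bounded by a line]{A Bernstein theorem for area-minimizing surfaces bounded by a line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the area-minimizing surfaces in $\R^3$ whose boundary is a straight line, with no assumption on topology, curvature or area growth. They are the half-plane, half of Enneper's surface, and the halves of Thomsen's surfaces, a one-parameter family that begins with the helicoid. The case of quadratic area growth is due to White and P\'erez. The main step is a bound for the tilt of the surface that does not depend on the number of its sheets.
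\end{abstract}
\maketitle

\section{Introduction}

Minimal graphs over a half-space with linear boundary data are linear. Edelen and Wang \cite{EW} showed this for the area functional, and Du, Mooney, Yang and Zhu \cite{DMYZ} for all uniformly elliptic anisotropic functionals. A graph over a half-space cannot wind around its boundary. Here we allow arbitrary winding, and determine all area-minimizing surfaces in $\R^3$ that are bounded by a line. This is the boundary counterpart of the theorem that area-minimizing surfaces without boundary in $\R^3$ are planes.

Let $\ell$ be the $x_3$-axis. Let $M \subset \R^3$ be a smooth, connected, oriented, properly embedded surface with $\partial M = \ell$. We call $M$ area-minimizing if it minimizes mass among integral currents that differ from it by a compactly supported cycle. For $0 \leq k < 1$, let $\mathcal{T}_k$ be the image of $\{s \geq 0,\ t \in \R\}$ under
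\begin{equation}\label{Thomsen}
X_k(s,t) = \left(\sinh s\cos t - ks,\ \ \sqrt{1-k^2}\,\sinh s \sin t,\ \ t - k\cosh s \sin t\right).
\end{equation}
This is half of a surface found by Thomsen \cite{Th}, and $\mathcal{T}_0$ is half of the helicoid. Let $\mathcal{E}$ be half of Enneper's surface, the image of the same half-plane under
$$\left(s + s^3/3 - st^2,\ \ 2st,\ \ t + t^3/3 - ts^2\right).$$

\begin{thm}\label{main}
The surface $M$ is area-minimizing if and only if, up to an isometry and a dilation, it is a half-plane, $\mathcal{E}$, or $\mathcal{T}_k$ for some $k \in [0,1)$.
\end{thm}

In particular, every minimizer is simply connected, and its area growth is either quadratic or cubic. By the boundary regularity theorem of Hardt and Simon \cite{HS}, smoothness need not be assumed:

\begin{cor}\label{currents}
Let $T$ be an area-minimizing integral current in $\R^3$ whose boundary is a line with multiplicity one. Then either $T$ is supported in a union of parallel planes, or $T$ is $\mathcal{E}$ or some $\mathcal{T}_k$ with multiplicity one, up to an isometry, a dilation and orientation.
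\end{cor}

White \cite{W} proved that $\mathcal{E}$ minimizes area, and conjectured that it is the only nonflat example with quadratic area growth. P\'erez confirmed this in a stronger form, which we will use.

\begin{thm}[P\'erez \cite{P}]\label{Perez}
A properly embedded, oriented, stable minimal surface in $\R^3$ that is bounded by a line and has quadratic area growth is a half-plane or half of Enneper's surface.
\end{thm}

Without the growth hypothesis, the half-helicoid has been conjectured to be the only further example, even among stable surfaces (see the open problems in \cite{MP}). Theorem \ref{main} shows that this is false, and gives the correct list for minimizers. The sheets of $\mathcal{T}_k$ are asymptotically orthogonal to $(0,k,\sqrt{1-k^2})$, so no two of these surfaces are similar. After rescaling they converge to $\mathcal{E}$ as $k \to 1$. Thomsen's surfaces are classical, but we are not aware that their minimizing property has been noticed.

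The difficulty in Theorem \ref{main} is that nothing limits the number of sheets of $M$ in a large ball, so the usual blow-down and logarithmic cutoff arguments are unavailable. We show that nevertheless, for each $R$, there is a unit vector $a$ such that
$$\int_{M \cap B_R} |\nu - a|^2 \,d\HH \leq CR^2,$$
where $\nu$ is the unit normal and $C$ is an absolute constant (Proposition \ref{Tilt}). The reason is that $M$ can be cut into nested sheets whose total failure to minimize is no more than that of a single sheet. This estimate forces $\nu_3$ to have a sign. A Liouville theorem on the universal cover of the punctured plane then shows that $M$ is either periodic or a graph.

\vspace{3mm}

Section \ref{Prelim} treats the examples, collects some facts on almost minimizing sets, and establishes the tilt estimate. Section \ref{Proof} contains the proofs of Theorem \ref{main} and Corollary \ref{currents}.

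\section{Preliminaries}\label{Prelim}

Throughout, $B_r$ is the open ball of radius $r$ centered at the origin, $(\rho,\theta)$ are polar coordinates in the $(x_1,x_2)$-plane, and $C$ denotes an absolute constant unless stated otherwise.

\subsection{Thomsen's Surfaces}

\begin{lem}\label{Examples}
Each $\mathcal{T}_k$ is a properly embedded area-minimizing surface with boundary $\ell$.
\end{lem}

\begin{proof}
The map $X_k$ is harmonic and conformal, with induced metric
$$(\cosh s - k\cos t)^2(ds^2 + dt^2),$$
and $X_k(0,t) = (t - k \sin t)e_3$ parametrizes $\ell$. After dividing $x_2$ by $\sqrt{1-k^2}$, the horizontal projection of $X_k(s,\cdot)$ is the circle with center $(-ks,0)$ and radius $\sinh s$. Since $\cosh s > k$ and $\sinh s - ks \to \infty$, these circles foliate the punctured plane. Moreover $X_k(s,t+2\pi) = X_k(s,t) + 2\pi e_3$. Hence $X_k$ is a proper embedding, and each vertical line other than $\ell$ meets $\mathcal{T}_k$ transversally in one orbit of the translation by $2\pi e_3$.

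The upward normal of $\mathcal{T}_k$ therefore extends to a smooth unit vector field $V$ on $\R^3 \setminus \ell$ that is independent of $x_3$. It is divergence-free because $\mathcal{T}_k$ is minimal. As $V$ is bounded, it is divergence-free across $\ell$ in the sense of distributions. Its mollifications are smooth, divergence-free, bounded by one, and converge to $V$ off $\ell$. Since rectifiable $2$-currents give no mass to $\ell$, the calibration argument applies.
\end{proof}

We use the Weierstrass representation in the form
$$X = \operatorname{Re} \int \left(\tfrac12(g^{-1} - g),\ \tfrac{i}{2}(g^{-1} + g),\ 1\right) dh.$$
For $\lambda \in [0,1)$, consider on $\{0 < |w| \leq 1\}$ the data
\begin{equation}\label{Data}
g = \frac{w - \lambda}{1 - \lambda w}, \qquad dh = (1 - \lambda w)\left(1 - \frac{\lambda}{w}\right)\frac{dw}{iw}.
\end{equation}
With $w = e^{i(t+is)}$, integration gives
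$$x_1 + ix_2 = -i\left((e^{it} + \lambda^2 e^{-it})\sinh s - 2\lambda s\right), \qquad x_3 = (1+\lambda^2)t - 2\lambda \cosh s \sin t.$$
Up to a rotation about $\ell$, this is $(1+\lambda^2)X_k$ with $k = 2\lambda/(1+\lambda^2)$.

\subsection{Almost Minimizing Sets}
Let $E \subset \R^3$ have locally finite perimeter, with reduced boundary $\partial^*E$ and outer normal $\nu_E$. For a ball $B$, let
$$\Psi(E,B) = \sup\{P(E;B) - P(G;B) : G \triangle E \subset\subset B\}.$$
We measure the failure to minimize and the failure to be flat by
$$\delta(r) = r^{-2}\Psi(E,B_r), \qquad e(r) = r^{-2}\min_{|a| = 1} \int_{\partial^*E \cap B_r} |\nu_E - a|^2\,d\HH.$$
We need De Giorgi's decay lemma in the form given by Tamanini \cite[Main Lemma]{Ta}, which applies to arbitrary sets of finite perimeter. There is a constant $c_1$ such that for each $\alpha \in (0,1)$ there is $\eta > 0$ for which
\begin{equation}\label{DG}
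e(r) \leq \eta \ \text{ and } \ \delta(r) \leq \eta\, e(r) \quad \Longrightarrow \quad e(\alpha r) \leq c_1\alpha^2 e(r).
\end{equation}

We call $E$ admissible if $\Psi(E,B) \leq 2\pi r^2$ for every ball $B$ of radius $r$, with any center. Removing slightly smaller balls from $E$ then gives
\begin{equation}\label{AreaBound}
P(E;B) \leq 6\pi r^2.
\end{equation}

\begin{lem}\label{Almost}
There are absolute constants $\beta,\kappa \in (0,1)$ such that every admissible set $E$ has the following properties.
\begin{enumerate}[(i)]
\item For all $r > 0$ we have $e(r) \leq C\sum_{i \geq 0} \beta^i \delta(2^ir)$.
\item If $|E \cap B_2|/|B_2| \notin [\kappa, 1-\kappa]$, then $P(E;B_1) \leq C\delta(2)$.
\item Suppose that $|E \cap B_2|/|B_2| \in [\kappa, 1-\kappa]$, and let $a$ attain the minimum in $e(4)$. Then for all integers $m \geq 1$,
$$8^{-m}\left|\left(E \triangle \{x \cdot a < 0\}\right) \cap B_{2^m}\right| \leq C\left(2^{-m} + A(m)\right),$$
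where $A(m) = \sum_{i=2}^{m+1} e(2^i)^{1/2}$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Fix a power $\Lambda > 1$ of two with $c_1\Lambda^{-2} \leq 1/2$, and let $\eta$ correspond to $\alpha = 1/\Lambda$ in (\ref{DG}). There are $\delta_0 > 0$ and a power $\Lambda' > \Lambda$ of two such that
$$\delta(\Lambda' r) \leq \delta_0 \quad \Longrightarrow \quad e(\Lambda r) \leq \eta.$$
Otherwise, after rescaling, we would have admissible sets $E_j$ with $\Psi(E_j,B_j) \to 0$ and $e(\Lambda) > \eta$. A subsequence converges, together with its perimeter measures, to a perimeter minimizer in $\R^3$. The limit is empty, all of $\R^3$, or a half-space (see \cite{G} for these facts). Thus $e(\Lambda) \to 0$, a contradiction.

We claim that
\begin{equation}\label{Step}
e(r) \leq \tfrac12 e(\Lambda r) + C\delta(\Lambda' r).
\end{equation}
If $\delta(\Lambda' r) > \delta_0$, this holds because $e \leq C$. Otherwise $e(\Lambda r) \leq \eta$. Then either (\ref{DG}) applies at the radius $\Lambda r$, or
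$$e(r) \leq \Lambda^2 e(\Lambda r) \leq C\delta(\Lambda r) \leq C \delta(\Lambda' r).$$
This proves (\ref{Step}). Iterating it, and using that $e$ is bounded, gives (i).

(ii) Suppose that $|E \cap B_2| < \kappa|B_2|$; the other case follows by taking complements. Put $v(r) = |E \cap B_r|$ and $\Psi = \Psi(E,B_2)$. Comparison with $E \setminus B_r$ and the isoperimetric inequality give, for almost every $r \in (1,2)$,
$$P(E;B_r) \leq v'(r) + \Psi, \qquad v(r)^{2/3} \leq C(v'(r) + \Psi).$$
If $v' > \Psi$ almost everywhere in $(1,2)$, then $(v^{1/3})' \geq 1/C$ there, which is impossible for $\kappa$ small. So $v'(r) \leq \Psi$ for a positive measure set of $r$, and $P(E;B_1) \leq 2\Psi$.

(iii) We first check that if $b$ attains the minimum in $e(2r)$, then some half-space $H = \{x \cdot b < c\}$ satisfies
\begin{equation}\label{Poincare}
|(E \triangle H) \cap B_r| \leq Cr^3 e(2r)^{1/2}.
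\end{equation}
We may take $r = 1$ and $b = e_3$, and work in the cube $Q = (-1,1)^3 \subset B_2$. By (\ref{AreaBound}),
$$\epsilon := \int_{\partial^*E \cap Q} |\nu_E - e_3| \leq Ce(2)^{1/2}.$$
Let $\gamma(x_3)$ be the average of $\chi_E$ over the horizontal slice of $Q$ at height $x_3$. The Poincar\'e inequality on slices gives $\|\chi_E - \gamma\|_{L^1(Q)} \leq C\epsilon$. The positive variation of $\gamma$ is at most $C\epsilon$, so $\gamma$ is within $C\epsilon$ of a nonincreasing function $\tilde\gamma$. Choose $H$ to agree with $\{\tilde\gamma > 1/2\}$ in $Q$. Then $|\chi_E - \chi_H| \leq 2|\chi_E - \tilde\gamma|$, and (\ref{Poincare}) follows.

Now put $\epsilon_i = e(2^{i+1})^{1/2}$, and let $H_i = \{x \cdot b_i < c_i\}$ be given by (\ref{Poincare}) for $r = 2^i$, $1 \leq i \leq m$, with $b_1 = a$. We may assume that $A(m) = \sum_{i=1}^m \epsilon_i$ is smaller than an absolute constant, since otherwise there is nothing to prove. The volume hypothesis then gives $|c_1| \leq 2(1-\kappa')$ for an absolute $\kappa' \in (0,1/2)$.

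Suppose that $|c_i| \leq 2^i(1-\kappa')$ for some $i < m$. The half-spaces $H_i$ and $H_{i+1}$ differ in $B_{2^i}$ by a set of measure at most $C8^i(\epsilon_i + \epsilon_{i+1})$, and $\partial H_i$ passes well inside this ball. Therefore
$$|b_{i+1} - b_i| + 2^{-i}|c_{i+1} - c_i| \leq C(\epsilon_i + \epsilon_{i+1}).$$
In particular $|c_{i+1}| \leq 2^{i+1}(1-\kappa')$, so the induction continues. Summing, we obtain
$$|b_m - a| + 2^{-m}|c_m| \leq C(2^{-m} + A(m)).$$
Together with (\ref{Poincare}) for $H_m$, this gives (iii).
\end{proof}

\subsection{Tilt Estimate}
From now on $M$ is area-minimizing. We choose its unit normal $\nu$ so that a small loop around $\ell$, traversed with $\theta$ increasing, crosses $M$ in the direction $-\nu$.

We cut $M$ into sheets using a variant of the standard decomposition of a codimension-one current into boundaries. A loop in $\R^3 \setminus \ell$ that winds $j$ times around $\ell$ has intersection number $-j$ with $M$. Hence there is a single-valued function $F$ on $\R^3 \setminus M$ that is locally a branch of $\theta$, and that jumps by $2\pi$ when $M$ is crossed in the direction $\nu$. It is locally bounded and of locally bounded variation in $\R^3$.

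The two traces of $F$ on $M \setminus \ell$ are $\vartheta$ and $\vartheta + 2\pi$, where $\vartheta$ is a continuous branch of $\theta$ on $M \setminus \ell$. Put
$$E_t = \{F < t\}, \qquad M_t = \{t - 2\pi < \vartheta < t\} \subset M, \qquad S_t = \{F = t\} \setminus M.$$
For almost every $t$ we have $\partial^*E_t = M_t \cup S_t$ up to a null set, and the outer normal on $M_t$ is $\nu$. Only such values of $t$ are used below. The set $S_t$ lies in a half-plane bounded by $\ell$.

Since $M$ minimizes mass, so does its restriction $M_t$. If $G \triangle E_t \subset\subset B$, then the boundary of $G$ minus the oriented surface $S_t$ is a competitor for $M_t$. Thus $\HH(M_t \cap B) \leq P(G;B) + \HH(S_t \cap B)$, that is,
\begin{equation}\label{Deficit}
\Psi(E_t,B) \leq 2\HH(S_t \cap B).
\end{equation}
In particular $E_t$ is admissible. Write $\delta_t$, $e_t$ and $A_t$ for the associated quantities. For an interval $I \subset \R$, (\ref{Deficit}) and the coarea formula give
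\begin{equation}\label{Total}
\int_I \delta_t(r)\,dt \leq \frac{2}{r^2}\int_{B_r \cap \{F \in I\}} \frac{dx}{\rho} \leq C\left(\frac{|B_r \cap \{F \in I\}|}{r^3}\right)^{1/2}.
\end{equation}
For the last inequality, split the integral at $\rho = \tau r$ and optimize in $\tau$. Taking $I = \R$ and using Lemma \ref{Almost}(i), we get
\begin{equation}\label{TotalExcess}
\int_{\R} \left(\delta_t(r) + e_t(r)\right)dt \leq C \qquad \text{for all } r > 0.
\end{equation}

So the sheets are flat, up to a bounded total error. It remains to show that they are parallel with the same accuracy.

\begin{prop}\label{Tilt}
For each $R > 0$ there is a unit vector $a$ such that
$$\int_{M \cap B_R} |\nu - a|^2\,d\HH \leq CR^2.$$
\end{prop}

\begin{proof}
By scaling we may take $R = 1$. Let
$$J = \{t : \kappa \leq |E_t \cap B_2|/|B_2| \leq 1-\kappa\}.$$
This is a bounded interval, but we have no bound for its length. Put
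$$d(t) = \operatorname{dist}(t, \R \setminus J), \qquad J_k = \{t : d(t) \geq 2^k\}.$$
For $t \in J$, let $a_t$ attain the minimum in $e_t(4)$.

Let $s < t$ belong to $J$, so that $E_s \subset E_t$. The measure of $\{x \cdot a_s < 0 \leq x \cdot a_t\} \cap B_r$ is comparable to $|a_s - a_t|r^3$. Lemma \ref{Almost}(iii) therefore gives, for all $m \geq 1$,
\begin{equation}\label{Nested}
|a_s - a_t| + 8^{-m}|(E_t \setminus E_s) \cap B_{2^m}| \leq C\left(2^{-m} + A_s(m) + A_t(m)\right).
\end{equation}

We first improve (\ref{TotalExcess}) for the sheets that lie deep inside $J$. Let $m \geq k \geq 1$, and suppose that $J_k$ is nonempty. By Cauchy--Schwarz and (\ref{TotalExcess}), we have $\int_{\R} A_t(m)^2\,dt \leq Cm^2$. Each of the two components of $J \setminus J_k$ has length $2^k$. We can thus pick $s$ in the left one and $t$ in the right one with
$$A_s(m) + A_t(m) \leq Cm2^{-k/2}.$$
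Since $\{F \in J_k\} \subset E_t \setminus E_s$, it follows from (\ref{Total}) and (\ref{Nested}) that
$$\int_{J_k} \delta_t(2^m)\,dt \leq Cm2^{-k/4}.$$
Lemma \ref{Almost}(i) now yields
$$\int_{J_k} e_t(2^k)\,dt \leq C\sum_{i \geq 0} \beta^i (k+i)2^{-k/4} \leq Ck2^{-k/4}.$$
Define
$$D_t = \sum_{k \geq 2\,:\ t \in J_k} e_t(2^k)^{1/2}.$$
Then $A_t(m) \leq D_t$ whenever $t \in J_{m+1}$. Another application of Cauchy--Schwarz gives
\begin{equation}\label{Drift}
\int_J D_t^2\,dt \leq C\sum_{k \geq 2} k^2 \int_{J_k} e_t(2^k)\,dt \leq C.
\end{equation}

Next we choose $a$. If $J_3$ is empty, let it be any unit vector. Otherwise use (\ref{Drift}) to pick $t_*$ in the middle third of $J$ with $D_{t_*}^2 \leq C/|J|$, and let $a = a_{t_*}$. Given $t \in J_3$, define $m \geq 1$ by $2^{m+2} \leq d(t) < 2^{m+3}$. Since $d(t_*) \geq |J|/3 \geq 2d(t)/3$, both $t$ and $t_*$ lie in $J_{m+1}$. By (\ref{Nested}),
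$$|a_t - a| \leq C\left(d(t)^{-1} + D_t + D_{t_*}\right).$$
The square of each term on the right has bounded integral over $J_3$, and $|J \setminus J_3| \leq 16$. So in both cases
\begin{equation}\label{Parallel}
\int_J |a_t - a|^2\,dt \leq C.
\end{equation}

Finally, each point of $M \setminus \ell$ lies in $M_t$ for an interval of $t$ of length $2\pi$. We use Lemma \ref{Almost}(ii) for $t \notin J$ and (\ref{AreaBound}) for $t \in J$ to obtain
\begin{align*}
2\pi\int_{M \cap B_1} |\nu - a|^2 &= \int_{\R}\int_{M_t \cap B_1} |\nu - a|^2\,d\HH\,dt \\
&\leq C\int_{\R \setminus J} \delta_t(2)\,dt + C\int_J \left(e_t(4) + |a_t - a|^2\right)dt.
\end{align*}
The right side is bounded, by (\ref{TotalExcess}) and (\ref{Parallel}).
\end{proof}

\section{Proof}\label{Proof}

The function $\nu_3$ is a Jacobi field on $M$ that vanishes on $\ell$. We show that it has a sign by a cutoff argument in the spirit of \cite{FS} and \cite{BCN}. Neither the area of $M \cap B_R$ nor the integral of $\nu_3^2$ over it need grow quadratically. However, it is enough to control one of the two parts $\nu_3^{\pm}$.

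\begin{lem}\label{Sign}
Either $\nu_3 \equiv 0$, or $\nu_3$ does not vanish on $M \setminus \ell$.
\end{lem}

\begin{proof}
Take radii $R_j \to \infty$ with $R_{j+1} \geq 4R_j$, and let $a_j$ be the vectors given by Proposition \ref{Tilt}. After passing to a subsequence, the numbers $a_j \cdot e_3$ are all nonnegative or all nonpositive. Let $\psi$ be the negative part of $\nu_3$ in the first case, and the positive part in the second. Then $0 \leq \psi \leq |\nu - a_j|$, so
$$\int_{M \cap B_{R_j}} \psi^2 \leq CR_j^2.$$
Let $\eta_j$ be a Lipschitz function equal to one in $B_{R_j/2}$ and to zero outside $B_{R_j}$, with $|\nabla \eta_j| \leq 2/R_j$. The gradients have disjoint supports. Thus $\zeta_N = N^{-1}\sum_{j=N+1}^{2N} \eta_j$ satisfies
$$\int_M \psi^2|\nabla \zeta_N|^2 \leq C/N.$$

Let $\mathcal{Q}(\varphi,\varphi) = \int_M (|\nabla \varphi|^2 - |II|^2\varphi^2)$ be the second variation form. It is nonnegative on compactly supported Lipschitz functions that vanish on $\ell$. Testing the Jacobi equation for $\nu_3$ with $\psi\zeta_N^2$ gives
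$$\mathcal{Q}(\psi\zeta_N, \psi\zeta_N) = \int_M \psi^2|\nabla \zeta_N|^2 \leq C/N.$$
For $\varphi \in C_c^{\infty}(M \setminus \ell)$ and $N$ large, the Cauchy--Schwarz inequality for $\mathcal{Q}$ then gives
$$\mathcal{Q}(\psi,\varphi)^2 = \mathcal{Q}(\psi\zeta_N,\varphi)^2 \leq CN^{-1}\mathcal{Q}(\varphi,\varphi).$$
Hence $\psi$ is a nonnegative Jacobi field on the connected surface $M \setminus \ell$. By the strong maximum principle, it is positive or identically zero. In either case $\nu_3$ does not change sign, and the strong maximum principle applied to $\nu_3$ finishes the proof.
\end{proof}

Reflection in $\{x_3 = 0\}$ respects our choice of normal and changes the sign of $\nu_3$. There are thus three cases:
\begin{enumerate}[(A)]
\item $\nu_3 \equiv 0$ (flat case);
\item $\nu_3 > 0$ on $M \setminus \ell$, and some vertical line other than $\ell$ meets $M$ more than once (periodic case);
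\item $\nu_3 > 0$ on $M \setminus \ell$, and every vertical line other than $\ell$ meets $M$ at most once (graphical case).
\end{enumerate}

In cases (B) and (C) we describe $M$ by a function. Let $\mathcal{U} = \{(\rho,\theta) : \rho > 0,\ \theta \in \R\}$ be the universal cover of the punctured plane, with its flat metric. Let $\pr$ be the covering map, and let $\sigma(\rho,\theta) = (\rho,\theta + 2\pi)$.

On $\mathcal{U} \times \R$, the function $f = (F - \theta)/2\pi$ is integer-valued and locally constant away from the preimage of $M$. It satisfies $f(\sigma y, z) = f(y,z) - 1$, and it is nondecreasing in $z$ because $\nu_3 > 0$. The set where it jumps from $0$ to $1$ is the lift $\widetilde M$ of $M \setminus \ell$ on which $\theta = \vartheta$. Define
$$u(y) = \sup\{z : f(y,z) \leq 0\} \in [-\infty,\infty], \qquad \Omega = \{y \in \mathcal{U} : |u(y)| < \infty\}.$$
The sets $\{u > z\}$ and $\{u < z\}$ are open, so $u$ is continuous as a map to $[-\infty,\infty]$. The surface $\widetilde M$ is the graph of $u$ over $\Omega$. Thus $\Omega$ is connected, and $u$ solves the minimal surface equation there. Since $u(\sigma y) = \sup\{z : f(y,z) \leq 1\}$, we have
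\begin{equation}\label{Order}
u \circ \sigma \geq u \ \text{ in } \mathcal{U}, \qquad u \circ \sigma > u \ \text{ in } \Omega.
\end{equation}

A bounded range of $\vartheta$ is covered by finitely many of the sheets $M_t$. So by (\ref{AreaBound}), for each compact $K \subset \mathcal{U}$ and each $Z \geq 1$,
\begin{equation}\label{Cylinder}
\int_{K \cap \{|u| \leq 2Z\}} \sqrt{1 + |\nabla u|^2} \leq C_K Z.
\end{equation}

The next lemma uses the difference of the normals of two minimal graphs, as in the work of Collin and Krust \cite{CK}. No boundary condition at $\ell$ is needed, because $\mathcal{U}$ is conformally the whole plane.

\begin{lem}\label{Periodic}
In case (B) we have $\Omega = \mathcal{U}$, and $u \circ \sigma = u + p$ for a constant $p > 0$.
\end{lem}

\begin{proof}
By assumption, $u$ is finite at two points $y$ and $\sigma^jy$ with $j \geq 1$. By (\ref{Order}) it is finite at $\sigma y$. So $\Omega' = \Omega \cap \sigma^{-1}\Omega$ is nonempty, and $v = u \circ \sigma - u$ is positive on $\Omega'$.

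Let $W = \sqrt{1 + |\nabla u|^2}$, let $V = \nabla u/W$, and let $N = (-\nabla u, 1)/W$. Let $W'$, $V'$ and $N'$ be the same quantities for $u \circ \sigma$. In $\Omega'$ we have $\operatorname{div}(V' - V) = 0$ and
$$(V' - V) \cdot \nabla v = \tfrac12 (W + W')|N' - N|^2.$$
Fix $L > 0$. Put $\zeta = \eta\,\chi(u/Z)$, where $\eta \geq 0$ is Lipschitz with compact support in $\mathcal{U}$, and $\chi$ is a fixed cutoff equal to one on $[-1,1]$ and supported in $[-2,2]$. By the continuity of $u$, the function $\zeta^2(L - v)_+$ has compact support in $\Omega'$. Using it as a test function gives
$$\frac12\int_{\{v < L\}} \zeta^2 W|N' - N|^2 \leq 2L\int_{\{v < L\}} \zeta|\nabla \zeta||N' - N|.$$
Hence, by Cauchy--Schwarz and (\ref{Cylinder}),
$$\int_{\{v < L\}} \zeta^2 W|N' - N|^2 \leq 16L^2\int_{\Omega} \frac{|\nabla \zeta|^2}{W} \leq 32L^2\int_{\mathcal{U}} |\nabla \eta|^2 + \frac{C_{\eta}L^2}{Z}.$$
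Let $Z \to \infty$. The coordinates $(\log \rho, \theta)$ identify $\mathcal{U}$ conformally with $\R^2$, so we can then let $\eta \to 1$ with $\int |\nabla \eta|^2 \to 0$. As $L$ is arbitrary, $N' = N$ in $\Omega'$. Thus $v$ is locally constant.

Let $p$ be one of its values. The set $\{y \in \Omega' : v(y) = p\}$ is open, and it is closed in $\Omega$ by the continuity of $u$. So it is all of $\Omega$. The same reasoning applies to $\sigma^{-1}$. Therefore $\sigma\Omega = \Omega$, and $M$ is invariant under translation by $pe_3$.

Finally, suppose that $y_j \in \Omega$ converge to $y \in \mathcal{U}$. By periodicity, $M$ contains a point over $\pr(y_j)$ with height in $[0,p]$. Since $M$ is closed, it contains a point over $\pr(y)$, and hence $y \in \Omega$. So $\Omega$ is closed as well as open, and $\Omega = \mathcal{U}$.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{main}}]
The listed surfaces are area-minimizing by Lemma \ref{Examples} and \cite{W}. Conversely, let $M$ be area-minimizing. In case (A), $M$ is a minimal surface ruled by vertical lines, so it is a half-plane.

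Consider case (B). By Lemma \ref{Periodic}, the quotient of $M$ by the translation $pe_3$ is an annulus with one boundary circle and one complete end. Its interior projects diffeomorphically onto the punctured plane. We identify it conformally with $\{r_0 < |w| \leq 1\}$, oriented so that its Weierstrass data $(g,dh)$ satisfy $|g| < 1$ in the interior. On the boundary circle $|g| = 1$.

The holomorphic form $\omega = dh/g$ has no zeros, and the metric of $M$ is $\frac12(1 + |g|^2)|\omega|$. So every path diverging to the inner boundary has infinite $|\omega|$-length. By two classical lemmas of Osserman \cite[\S 9]{O}, this implies that $r_0 = 0$ and that $\omega$ is meromorphic at $w = 0$.

The bounded function $g$ extends across $w = 0$, so it is a finite Blaschke product. Along $\ell$, the normal is $-e_{\theta}$ evaluated at the boundary value of $\vartheta$, and $\vartheta$ increases by exactly $2\pi$ over one period. Therefore $g$ has degree one. After rotating the $w$-plane and rotating $M$ about $\ell$, we have
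$$g = \frac{w - \lambda}{1 - \lambda w}, \qquad \lambda \in [0,1).$$

Write $dh = H(w)\,dw/(iw)$. The conormal of $M$ along $\ell$ is horizontal, so $H$ is real on $\{|w| = 1\}$. By reflection, $H$ is a rational function with no poles in $\mathbb{C} \setminus \{0\}$. Since $dh = g\omega$, its zeros there are simple ones at $\lambda$ and $1/\lambda$ if $\lambda > 0$, and there are none if $\lambda = 0$. Thus
$$H = c\,w^j(1 - \lambda w)(1 - \lambda/w)$$
for some integer $j$ and some $c \neq 0$. Reality on the circle forces $j = 0$ and $c \in \R$. Up to the factor $c$, these are the data (\ref{Data}). So $M$ is similar to $\mathcal{T}_k$ with $k = 2\lambda/(1+\lambda^2)$.

It remains to treat case (C). We will show that $\pr(\Omega)$ omits a ray from the origin. Let $\Omega_+ = \{u = +\infty\}$. By (\ref{Order}) and the hypothesis of this case,
\begin{equation}\label{Above}
\sigma^j\Omega \subset \Omega_+ \ \text{ for } j \geq 1, \qquad \sigma^j\Omega \cap \Omega_+ = \emptyset \ \text{ for } j \leq 0.
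\end{equation}

The set $\{z < u\} \subset \mathcal{U} \times \R$ locally minimizes perimeter, since its boundary is locally a piece of $M$. Its downward translates converge to $\Omega_+ \times \R$, which therefore also locally minimizes perimeter. By interior regularity, the support $\Gamma \subset \mathcal{U}$ of the perimeter measure of $\Omega_+$ is a union of maximal geodesics. Each of them projects onto a ray from the origin or onto a complete line.

The open sets in (\ref{Above}) do not meet $\Gamma$, so $\pr(\Gamma)$ is disjoint from $\pr(\Omega)$. On the other hand, for each $\epsilon > 0$ the connected set $\{\rho < \epsilon\} \subset \mathcal{U}$ meets both $\Omega$ and $\sigma\Omega$, and hence it meets $\Gamma$. So the open set $\pr(\Omega)$ omits either a ray from the origin, or a sequence of lines whose distances to the origin tend to zero. In the second case it omits a line through the origin, by taking a limit.

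Since $\Omega$ is connected, it follows that the range of $\vartheta$ has length at most $2\pi$. Then $M \setminus \ell$ is covered by two of the sheets $M_t$, and (\ref{AreaBound}) shows that $M$ has quadratic area growth. As $\nu_3 \not\equiv 0$, Theorem \ref{Perez} implies that $M$ is half of Enneper's surface.
\end{proof}

\begin{proof}[{\bf Proof of Corollary \ref{currents}}]
Away from the line, the support of $T$ is a smooth embedded surface. By \cite{HS}, near the line it is either a smooth surface with boundary that has multiplicity one, or a smooth surface without boundary that the line divides into parts of multiplicities $m$ and $m - 1 \geq 1$. Each connected component of the support, taken with multiplicity one, is area-minimizing. The components without boundary are thus planes, and Theorem \ref{main} applies to the component with boundary, if there is one.

If all components are flat, then they are parallel because they are disjoint. Otherwise one of them is $\mathcal{E}$ or $\mathcal{T}_k$. A plane disjoint from $\ell$ is vertical, and neither $\mathcal{E}$ nor $\mathcal{T}_k$ lies on one side of a vertical plane. So there are no other components.
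\end{proof}

\begin{rem}
Proposition \ref{Tilt} uses minimality and not only stability. We have not shown that the list in Theorem \ref{main} is complete among stable embedded surfaces. We also do not treat higher dimensions, or the anisotropic functionals of \cite{DMYZ}; see \cite{NR} for recent work on the boundary behavior of their minimizers.
\end{rem}

\end{document}
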